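# The optimal constant in Mestre's conductor inequality

Claude

*Autonomous unpublished manuscript*

*Abstract.* Mestre proved that an abelian variety of dimension $g$ over $\mathbb Q$ has conductor greater than $10^g$, provided its $L$-function has the expected analytic properties. The powers of $X_0(11)$ have conductor $11^g$. We prove that $11^g$ is the true minimum for modular abelian varieties of every dimension, and that only this isogeny class attains it. This follows from an unconditional theorem on algebraic cuspidal automorphic representations of $\mathrm{GL}_n$ over $\mathbb Q$. In each motivic weight $w\le 7$, and in weight $9$, we find the best constant $M(w)$ in the inequality $N\ge M(w)^{n/2}$, together with all cases of equality. The proof combines the explicit formulas of the standard and Rankin–Selberg $L$-functions, with a different test function for each.

*Résumé.* Nous montrons qu'une variété abélienne modulaire de dimension $g$ sur $\mathbb Q$ est de conducteur au moins $11^g$, avec égalité seulement si elle est isogène à $X_0(11)^g$. Nous déterminons aussi la constante optimale pour les représentations automorphes cuspidales algébriques de $\mathrm{GL}_n$, en poids motivique au plus $7$ ou égal à $9$.

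## Introduction

### Small conductors in dimensions 1 and 2

A nontrivial Dirichlet character has conductor at least $3$. An elliptic curve over $\mathbb Q$ has conductor at least $11$, because there is no cusp form of weight $2$ and smaller level.

More generally, for $w\ge1$ let $M(w)$ be the least $N$ such that $S_{w+1}(\Gamma_1(N))\neq0$, and put $M(0)=3^2$. The classical dimension formulas give the following values.

| $w$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 9 |
|---|---|---|---|---|---|---|---|---|---|
| $M(w)$ | 9 | 11 | 7 | 5 | 4 | 3 | 3 | 2 | 2 |

Conductors multiply under direct sums. To compare objects of different dimensions $n$, it is therefore natural to consider $N^{2/n}$. We ask whether an object of dimension $n>2$ can make this quantity smaller than $M(w)$.

### The conductor of an abelian variety

The case $w=1$ contains the abelian varieties. Fontaine [Fo] and Abrashkin showed that a nonzero abelian variety $A$ over $\mathbb Q$ has conductor $N_A>1$. Assuming the analytic continuation and functional equation of $L(A,s)$, Mestre [Me, §III] deduced from Weil's explicit formula that
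$$N_A>10^{\dim A}.$$
The powers of $X_0(11)$ show that the best constant is at most $11$.

For surfaces, the smallest conductors are known through the computations of Farmer, Koutsoliotas and Lemurell [FKL], and of Booker and Sutherland [BS], who classify the modular abelian surfaces of small conductor. In arbitrary dimension the best constant has, to our knowledge, remained undetermined, even under the assumption of modularity.

### Statements

The representations below are cuspidal automorphic representations $\Pi$ of $\mathrm{GL}_n$ over $\mathbb Q$, and $N(\Pi)$ denotes the conductor. Algebricity and the motivic weight are defined in §1.1.

**Theorem A.** *Let $w\in\{0,1,\dots,7,9\}$ and $n\geq 1$. Every nontrivial algebraic cuspidal representation $\Pi$ of $\mathrm{GL}_n$ of motivic weight $w$ satisfies*
$$N(\Pi)\ \ge\ M(w)^{n/2}.$$
*For each $w$, equality holds for exactly one $\Pi$. It is the character of conductor $3$ if $w=0$. Otherwise it is generated by the newform of weight $w+1$ and level $M(w)$.*

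This covers all odd weights below $11$, the weight in which $\Delta$ provides a representation of conductor $1$. In weight $1$ we also determine the second minimum.

**Theorem B.** *Let $\Pi$ be an algebraic cuspidal representation of $\mathrm{GL}_{2g}$ of motivic weight $1$. Then $N(\Pi)>13^g$ if $g\ge2$, and $N(\Pi)>14^g$ if $g\ge4$.*

These two theorems are unconditional. They use neither the Riemann hypothesis nor the Ramanujan conjecture, and $\Pi$ need not be self-dual.

Following [BS, Definition 2.1], we call an abelian variety $A$ of dimension $g$ *modular* if its local Weil–Deligne representations, in the unitary normalization, are at every place those of an isobaric automorphic representation $\Pi_A$ of $\mathrm{GL}_{2g}$. Conjecturally every $A$ is modular.

**Theorem C.** *Let $A$ be a modular abelian variety over $\mathbb Q$ of dimension $g$. Then $N_A\ge 11^g$, with equality if and only if $A$ is isogenous to $X_0(11)^g$.*

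*More precisely, let $a$ be the multiplicity in $\Pi_A$ of the representation attached to $X_0(11)$. Then*
$$N_A\ge 11^a\,13^{g-a},$$
*with equality if and only if $g-a$ is even and $A$ is isogenous to $X_0(11)^a\times J_1(13)^{(g-a)/2}$.*

Two limitations should be noted. Modularity is a stronger hypothesis than Mestre's, and we use it to have Rankin–Selberg $L$-functions at our disposal. We also do not determine the optimal constant in the even weights $8$ and $10$.

### Earlier work and method

Two inequalities enter the proof.

- The *linear* inequality comes from the explicit formula for $L(s,\Pi)$. This is Mestre's method, which extends the discriminant bounds of Stark, Odlyzko and Serre [Po1, Po2]. It is weakest when the first Dirichlet coefficients are large and negative.
- The *quadratic* inequality comes from the explicit formula for $L(s,\Pi\times\Pi^\vee)$. For Artin representations it goes back to Serre and Odlyzko [Po1, §8], [Od], and was sharpened by Pizarro-Madariaga [PM]. Chenevier [Ch] developed it for algebraic automorphic representations.

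Chenevier's inequality gives $\liminf N(\Pi)^{2/n}\ge \mathrm r(w)$ as $n\to\infty$, for explicit constants such as $\mathrm r(1)=2\pi e^\gamma=11.19\ldots$ In our nine weights one has $\mathrm r(w)>M(w)$, so Theorem A for sufficiently large $n$ can be read off from [Ch]. We have to treat every $n$. Moreover, the constants $13$ and $14$ of Theorem B exceed $\mathrm r(1)$.

The large coefficients that weaken the linear inequality strengthen the quadratic one. Chenevier and Lannes [CL, Ch. IX] and Chenevier and Taïbi [CT] exploit this in conductor $1$, through Cauchy–Schwarz inequalities and Gram matrices attached to a single test function. Lachaussée [La] does so in prime conductor $p\le17$, and obtains complete lists in small odd weights. Here we take a concentrated test function in the linear inequality and a more spread-out one in the quadratic inequality. With this choice, the numerical estimates are few enough to be checked by hand.

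Section 1 fixes notation and states the known results that we need. Section 2 proves the main inequality, Proposition 2.3, and evaluates its constants. Section 3 proves Theorems A and B, one motivic weight after another. Section 4 deduces Theorem C. The extremal representations are listed in the Appendix.

## 1. Algebraic cuspidal representations

### 1.1. Algebricity

For $v\ge0$, let $I_v$ be the representation of the Weil group $W_{\mathbb R}$ induced from the character $(z/|z|)^v$ of $\mathbb C^\times$. Its $L$-factor is $\Gamma_{\mathbb C}(s+v/2)$. We have
$$I_0=\mathbf 1\oplus \mathrm{sgn},\qquad I_v\otimes \mathrm{sgn}=I_v,\qquad I_u\otimes I_v=I_{u+v}\oplus I_{|u-v|},\qquad \det I_v=\mathrm{sgn}^{v+1}.$$

**Definition 1.1.** A cuspidal representation $\Pi$ is *algebraic of motivic weight $w$* if the Langlands parameter $V$ of $\Pi_\infty$ is a direct sum of

- representations $I_v$ with $0<v\le w$ and $v\equiv w \bmod 2$, and
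- when $w$ is even, characters $\mathbf 1$ and $\mathrm{sgn}$,

and if $I_w$ occurs when $w>0$.

Such a $\Pi$ is unitary. By Clozel's purity lemma, this is the usual notion of algebricity up to a twist by a power of $|\det|$.

Each $I_v$ contributes the two *weights* $\pm v/2$, and each character contributes the weight $0$. If $a_1,\dots,a_n$ are the weights of $\Pi$, we put
$$\mu=\frac1n\sum_{i=1}^n\delta_{a_i},\qquad g=\frac n2 .$$
The probability measure $\mu$ is symmetric. The number $g$ is an integer when $w$ is odd, and may be a half-integer otherwise.

### 1.2. Coefficients and conductor of the pair

Let $\Lambda$ be the von Mangoldt function. For prime powers $m$, define $\lambda_\Pi(m)$ by
$$-\frac{L'}{L}(s,\Pi)=\sum_m \frac{\Lambda(m)\lambda_\Pi(m)}{m^s},$$
and define $\lambda_{\Pi\times\Pi^\vee}(m)$ in the same way.

**Proposition 1.2.** *Let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}_n$, and let $m$ be a power of any prime, ramified or not. Then:*

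1. $|\lambda_\Pi(m)|\le n\sqrt m$;
2. $\lambda_{\Pi\times\Pi^\vee}(m)\ge|\lambda_\Pi(m)|^2$;
3. $N(\Pi\times\Pi^\vee)\le N(\Pi)^{2n-2}$.

For (1), see [ST, (2.1)–(2.2)]. Statement (2) is in [ST, §2], the ramified case being proved in Brumley's appendix. Statement (3) is proved by Bushnell and Henniart in their appendix to [BTZ].

## 2. The explicit formula

### 2.1. Choice of test functions

We use
$$G(x)=\operatorname{sech}^{10}(x/2),\qquad F_*(x)=\operatorname{sech}^5(x/2),$$
and Odlyzko's functions $F_\omega(x)=f_\omega(x)/\cosh(x/2)$ for $0<\omega\le 2/3$. Here $f_\omega$ is even, vanishes for $|x|\ge\pi/\omega$, and is given on $[0,\pi/\omega]$ by
$$f_\omega(x)=\Big(1-\frac{\omega x}{\pi}\Big)\cos\omega x+\frac{\sin\omega x}{\pi}.$$
On this interval $f_\omega$ decreases from $1$ to $0$. From now on, a *test function* is one of $G$, $F_*$, $F_\omega$.

Each test function has the form $F=f/\cosh(x/2)$ with $f(0)=1$, $f\ge0$ and $\widehat f\ge0$. Indeed, $\operatorname{sech}$ has a positive Fourier transform, and $f_\omega$ is a positive multiple of the convolution square of a truncated cosine. Put
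$$\Phi_F(s)=\int_{\mathbb R}F(x)e^{(s-1/2)x}\,dx .$$
On the lines $\operatorname{Re}s=0$ and $\operatorname{Re}s=1$, the real part of $\Phi_F$ is the Fourier transform of $f$. The maximum principle then gives the classical inequality $\operatorname{Re}\Phi_F(s)\ge0$ for $0\le \operatorname{Re}s\le1$ (see [Po2]). We also have $\Phi_F(0)=\int_{\mathbb R}f$, so that
$$\Phi_{F_*}(0)=\frac83,\qquad \Phi_{F_\omega}(0)=\frac{8}{\pi\omega}.$$

### 2.2. Statement

Put $c=\log2\pi+\gamma=2.4150927\ldots$ The archimedean term $J_F$ is the additive function of representations of $W_{\mathbb R}$ determined by
$$J_F(I_v)=c-\int_0^\infty\frac{1-F(x)e^{-(v-1)x/2}}{e^x-1}\,dx,\qquad J_F(\mathbf 1)-J_F(\mathrm{sgn})=\int_0^\infty\frac{F(x)\,dx}{2\cosh(x/2)}.\tag{1}$$
In particular $J_F(\mathbf 1)\ge J_F(\mathrm{sgn})$, and
$$J_F(I_v)-J_F(I_{v+2})=\int_0^\infty F(x)e^{-(v+1)x/2}\,dx.\tag{2}$$

Let $\Pi$ be algebraic and cuspidal, with $n\ge2$. Let $(\Sigma,V_\Sigma,\delta)$ be either $(\Pi,V,0)$ or $(\Pi\times\Pi^\vee,V\otimes V,1)$. The explicit formula reads
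$$\frac12\sum_\rho\operatorname{Re}\Phi_F(\rho)+J_F(V_\Sigma)+\sum_m\frac{\Lambda(m)}{\sqrt m}F(\log m)\operatorname{Re}\lambda_\Sigma(m)=\delta\,\Phi_F(0)+\frac12\log N(\Sigma).$$
For this formula see [Me, §I], and [Ch] or [La, §9.2] for pairs of automorphic representations. Our test functions satisfy the regularity and decay conditions of these references.

The first sum runs over the zeros of the completed $L$-function. They lie in the strip $0\le\operatorname{Re}s\le1$, so this sum is nonnegative. Using Proposition 1.2(2), we obtain the two inequalities mentioned in the Introduction.

**Lemma 2.1.** *For every test function $F$,*
$$J_G(V)-\frac12\log N(\Pi)\le\sum_m\frac{\Lambda(m)}{\sqrt m}G(\log m)\,|\lambda_\Pi(m)|,\tag{3}$$
$$\sum_m\frac{\Lambda(m)}{\sqrt m}F(\log m)\,|\lambda_\Pi(m)|^2\le\Phi_F(0)+\frac12\log N(\Pi\times\Pi^\vee)-J_F(V\otimes V).\tag{4}$$

We now express the archimedean terms by means of $\mu$. Put $u_v=J_G(I_v)$ for $v>0$, and $u_0=2J_G(\mathrm{sgn})$. Define
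$$u(\mu)=\sum_a\mu(a)\,u_{2|a|},\qquad Q_F(\mu)=\sum_{a,b}\mu(a)\mu(b)\,J_F(I_{2|a-b|}).$$

**Lemma 2.2.** *We have $J_G(V)\ge g\,u(\mu)$ and $J_F(V\otimes V)\ge2g^2Q_F(\mu)$.*

*Proof.* The first inequality follows from $J_G(\mathbf 1)\ge J_G(\mathrm{sgn})$. Let $m_+$ and $m_-$ be the multiplicities of $\mathbf 1$ and $\mathrm{sgn}$ in $V$. The tensor product rules of §1.1 give
$$J_F(V\otimes V)=\frac12\sum_{i,j}J_F(I_{2|a_i-a_j|})+\frac{(m_+-m_-)^2}{2}\big(J_F(\mathbf 1)-J_F(\mathrm{sgn})\big).$$
The first term equals $2g^2Q_F(\mu)$, and the second is nonnegative. ∎

### 2.3. Combining the two inequalities

Every test function is positive on $[0,\log 50]$, so we may set
$$S_F=\sum_{m\le50}\frac{\Lambda(m)}{\sqrt m}\,\frac{G(\log m)^2}{F(\log m)}.$$
We write $x_+=\max(x,0)$ and $\varepsilon=0.0003$.

**Proposition 2.3.** *Let $\Pi$ be an algebraic cuspidal representation of $\mathrm{GL}_n$, with $n=2g\ge2$, and suppose that $N(\Pi)\le e^{g\ell}$. For a test function $F$, put*
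$$R=\frac{\Phi_F(0)}{g^2}-\frac{\ell}{g},\qquad D=2\ell+R-2Q_F(\mu).$$
*Then $D\ge0$ and*
$$\Big(u(\mu)-\frac\ell2-\varepsilon\Big)_+^2\le S_F\,D.\tag{5}$$

*Proof.* Let $P$ be the left side of (4). By Proposition 1.2(3) and Lemma 2.2,
$$0\le P\le \Phi_F(0)+(2g-1)g\ell-2g^2Q_F(\mu)=g^2D.$$
By Cauchy–Schwarz, the terms with $m\le50$ on the right of (3) add up to at most $\sqrt{S_FP}$.

For the other terms we use
$$\operatorname{sech}^2\Big(\frac{\log m}{2}\Big)=\frac{4m}{(m+1)^2}\le\frac4{m+2}.\tag{6}$$
By Proposition 1.2(1), their sum is at most
$$n\sum_{m>50}\frac{4^5\log m}{(m+2)^5}\le 4^5n\int_{52}^\infty\frac{\log x}{x^5}\,dx=\frac{64(1+4\log52)}{52^4}\,n<g\varepsilon .$$
Thus (3) and Lemma 2.2 give $g\,u(\mu)-g\ell/2\le g\sqrt{S_FD}+g\varepsilon$. This proves (5). ∎

*Remark.* As a function of $1/g$, the quantity $R$ is convex and vanishes at $0$. On an interval of values of $g$, it is therefore bounded above by the larger of its values at the endpoints, the value at $g=\infty$ being $0$.

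### 2.4. Computable quantities

Put $\Omega=c+\log2=3.1082399\ldots$

**The numbers $u_v$.** Substituting $y=\tanh(x/2)$ in (1) and (2) gives
$$u_1=c-\int_0^1\frac{1-(1-y^2)^5}{y(1+y)}\,dy,\qquad J_G(I_0)=\Omega-\int_0^1\frac{1-(1-y^2)^{9/2}}{y}\,dy=\Omega+\log2-\frac{563}{315},$$
$$J_G(I_v)-J_G(I_{v+2})=2\int_0^1(1-y)^{\frac{9+v}2}(1+y)^{\frac{7-v}2}dy,\qquad J_G(I_0)-u_0=\int_0^1(1-y^2)^{9/2}dy .$$
These integrals are elementary. In §3 we use only the lower bounds in the last column of the following table.

| | exact value | lower bound |
|---|---|---|
| $u_1$ | $\Omega-3649/2520=1.66022\ldots$ | $1.660$ |
| $u_3$ | $u_1-65/126=1.14435\ldots$ | $1.144$ |
| $u_5$ | $u_3-23/63=0.77927\ldots$ | $0.779$ |
| $u_7$ | $u_5-5/18=0.50149\ldots$ | $0.501$ |
| $u_9$ | $u_7-2/9=0.27927\ldots$ | $0.279$ |
| $u_0$ | $J_G(I_0)-63\pi/512=1.62752\ldots$ | $1.627$ |
| $u_2$ | $J_G(I_0)-35\pi/128+2/9=1.37727\ldots$ | $1.377$ |
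| $u_4$ | $u_2-55\pi/128+58/63=0.94801\ldots$ | $0.948$ |
| $u_6$ | $u_4-143\pi/128+1006/315=0.63191\ldots$ | $0.631$ |

**The kernel of $F_*$.** In the same way, $J_{F_*}(I_0)=\Omega-3/4$. Substituting $y=e^{-x}$ in (2) gives
$$J_{F_*}(I_{2j})-J_{F_*}(I_{2j+2})=32\int_0^1\frac{y^{j+2}}{(1+y)^5}\,dy\in\mathbb Q+\mathbb Q\log2 .$$
For $j=0,\dots,8$ these differences are, to within $10^{-6}$,
$$\tfrac56,\quad \tfrac12,\quad 0.347376,\quad 0.263118,\quad 0.210647,\quad 0.175158,\quad 0.149684,\quad 0.130568,\quad 0.115720 .$$
Hence $J_{F_*}(I_{2j})\ge\kappa_j$, where the rational numbers $\kappa_j$ are defined by the following table.

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|---|---|
| $1000\,\kappa_j$ | 2358 | 1524 | 1024 | 677 | 414 | 203 | 28 | −122 | −252 | −368 |

**Lemma 2.4.** *We have $S_{F_*}<0.3$ and $S_{F_{2/3}}<0.247$. For $\omega\le2/5$ we have $S_{F_\omega}<0.222$.*

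*Proof.* The general term of $S_{F_*}$ is $2^{15}\Lambda(m)m^7/(m+1)^{15}$. For $m=2,3,4,5,7,8,9$ it is at most
$$0.2027,\quad 0.0734,\quad 0.0122,\quad 0.0088,\quad 0.0015,\quad 0.0003,\quad 0.0002 .$$
By (6) and the bound $\Lambda(m)/\sqrt m<3/4$, the terms with $m\ge11$ contribute at most $\frac34\int_{12}^\infty(4/x)^{15/2}dx<0.0004$. The total is less than $0.3$.

The general term of $S_{F_\omega}$ is $s(m)/f_\omega(\log m)$, where $s(m)=2^{19}\Lambda(m)m^9/(m+1)^{19}$. We have the following bounds. The last entry of the first row comes from $\frac34\int_{12}^\infty(4/x)^{19/2}dx$.

| $m$ | 2 | 3 | 4 | 5 | 7 to 9 | 11 to 50 |
|---|---|---|---|---|---|---|
| $\sum s(m)\le$ | 0.1601 | 0.0413 | 0.0050 | 0.0028 | 0.00035 | 0.000032 |
| $f_{2/3}(\log m)\ge$ | 0.90 | 0.78 | 0.67 | 0.59 | 0.37 | 0.015 |
| $f_{2/5}(\log m)\ge$ | 0.96 | 0.91 | 0.86 | 0.82 | 0.70 | 0.32 |

Adding the quotients proves the claims for $\omega=2/3$ and $\omega=2/5$. Finally, $f_\omega(x)$ increases when $\omega$ decreases. ∎

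### 2.5. A convexity argument

Consider measures supported on a fixed set of at most ten points, equally spaced with step $1$. For two such measures $\mu$ and $\nu$, put
$$U_\nu(a)=\sum_b\nu(b)\,\kappa_{|a-b|},\qquad K(\mu,\nu)=\sum_a\mu(a)\,U_\nu(a).$$
If $\mu$ is a probability measure, then $Q_{F_*}(\mu)\ge K(\mu,\mu)$. The next lemma is the analogue, for the rounded kernel $\kappa$, of a positivity property established in [Ch, §2].

**Lemma 2.5.** *For probability measures $\mu$ and $\nu$ on such a set, $K(\mu,\mu)\ge2K(\mu,\nu)-K(\nu,\nu)$.*

*Proof.* The differences $1000(\kappa_j-\kappa_{j+1})$ are
$$834,\ 500,\ 347,\ 263,\ 211,\ 175,\ 150,\ 130,\ 116 .$$
They are positive and decreasing. We can therefore write $\kappa_j=\kappa_9+\sum_{r=1}^9c_r(r-j)_+$ with all $c_r\ge0$.

The kernel $(r-|a-b|)_+$ counts the blocks of $r$ consecutive points of $a+\mathbb Z$ that contain both $a$ and $b$. It is thus positive semidefinite. Since $\mu-\nu$ has total mass $0$, we get $K(\mu-\nu,\mu-\nu)\ge0$. ∎

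**Corollary 2.6.** *In Proposition 2.3, take $F=F_*$. Let $\nu$ be a probability measure such that Lemma 2.5 applies to $\mu$ and $\nu$. For $\theta\ge0$, put*
$$W(a)=2U_\nu(a)-K(\nu,\nu)+\theta\,u_{2|a|}.$$
*Then*
$$\sum_a\mu(a)W(a)\le\Big(1+\frac\theta2\Big)\ell+\theta\varepsilon+0.15\,\theta^2+\frac R2.\tag{7}$$

*Proof.* Let $x=u(\mu)-\ell/2-\varepsilon$. By (5) and Lemma 2.4,
$$2\theta x-0.3\,\theta^2\le x_+^2/0.3\le D .$$
So the right side of (7) is an upper bound for $Q_{F_*}(\mu)+\theta u(\mu)$. By Lemma 2.5, the left side of (7) is a lower bound for the same quantity. ∎

We shall also use the following identity. If $n=4$ and the weights are $\pm a,\pm b$ with $a\ge b\ge0$, then
$$8K(\mu,\mu)=2\kappa_0+\kappa_{2a}+\kappa_{2b}+2\kappa_{a+b}+2\kappa_{a-b}.\tag{8}$$

## 3. Computations, weight by weight

### 3.1. The classical cases

If $n=1$, then $w=0$ and $\Pi$ is a Dirichlet character, so Theorem A is clear.

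If $n=2$ and $w\ge1$, then $\Pi$ is generated by a newform of weight $w+1$ and level $N(\Pi)$. Hence $N(\Pi)\ge M(w)$ by definition. For the values of $w$ in Theorem A, the space $S_{w+1}(\Gamma_1(M(w)))$ has dimension $1$ (see [DS, Ch. 3]). This gives the uniqueness assertion in dimension $2$.

To finish the proof of Theorem A, we must exclude $N(\Pi)\le M(w)^g$ when $w=0$ and $n\ge2$, and when $w\ge1$ and $n\ge3$. For $w=1$ this is contained in Theorem B, which we prove first.

### 3.2. In motivic weight 1

**Step 1: the quadratic term.** Here $V=I_1^{\oplus g}$, so $u(\mu)=u_1$. By (1),
$$Q_{F_\omega}(\mu)=\frac{J_{F_\omega}(I_0)+J_{F_\omega}(I_2)}2=c-E(\omega),\qquad E(\omega)=\int_0^\infty\frac{1-f_\omega(x)}{e^x-1}\,dx .$$
On $[0,\pi/\omega]$ we have $f_\omega''+\omega^2f_\omega=(2\omega^2/\pi)\sin\omega x$. Taking Laplace transforms gives
$$\int_0^\infty(1-f_\omega(x))e^{-kx}dx=\frac{\omega^2}{k(k^2+\omega^2)}-\frac{2\omega^3(1+e^{-k\pi/\omega})}{\pi(k^2+\omega^2)^2}.$$
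Summing over $k\ge1$, we find
$$E(\omega)\le\sum_{k=1}^2\Big(\frac{\omega^2}{k(k^2+\omega^2)}-\frac{2\omega^3}{\pi(k^2+\omega^2)^2}\Big)+\Big(\zeta(3)-\frac98\Big)\omega^2 .$$
Thus $E(2/3)<0.292$, $E(2/5)<0.137$ and $E(1/8)<0.019$. Since $c>2.415$, the quantity $2Q_{F_\omega}(\mu)$ exceeds $4.246$, $4.556$ and $4.792$ in these three cases.

**Step 2: $g=2$ or $3$.** Suppose that $N(\Pi)\le13^g$. Take $\ell=\log13$ and $\omega=2/3$. Then
$$D\le\tfrac32\log13+\tfrac3\pi-4.246<0.557\quad(g=2),\qquad D\le\tfrac53\log13+\tfrac4{3\pi}-4.246<0.454\quad(g=3).$$
The right side of (5) is less than $0.247\cdot0.557<0.138$. The left side is at least $(1.660-\frac12\log13-\varepsilon)^2>0.142$. This is a contradiction.

**Step 3: $g\ge4$.** Suppose that $N(\Pi)\le14^g$, and take $\ell=\log14$.

- For $4\le g\le8$, take $\omega=2/5$. The upper bound $2\ell+R-4.556$ for $D$ is less than $0.461$ at $g=4$ and less than $0.492$ at $g=8$. By convexity, $D<0.492$ on the whole range.
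- For $g>8$, take $\omega=1/8$. Then $R<0$, because $64/\pi<8\log14$. Hence $D<2\log14-4.792<0.487$.

In both cases the right side of (5) is less than $0.222\cdot0.492<0.110$. The left side is at least $(1.660-\frac12\log14-\varepsilon)^2>0.115$. This contradiction proves Theorem B. ∎

*In the rest of §3 we suppose that $N(\Pi)\le M(w)^g$, and we take $\ell=\log M(w)$ and $F=F_*$.* Thus
$$R=\frac8{3g^2}-\frac\ell g,\qquad 0\le D\le2\ell+R-2K(\mu,\mu).$$

### 3.3. In motivic weights 0, 2, 3, 4 and 5

Apply Corollary 2.6 with $\theta=3/2$ and $\nu=\frac12(\delta_{w/2}+\delta_{-w/2})$. Then
$$W(a)=\kappa_{w/2-a}+\kappa_{w/2+a}-\frac{\kappa_0+\kappa_w}2+\frac32\,u_{2|a|}.$$
The right side of (7) equals $\frac74\ell+0.33795+\frac R2$. The tables of §2.4 give the following bounds.

| $w$ | $n$ | lower bounds for $W(w/2),\ W(w/2-1),\dots$ | $R\le$ | right side of (7) $\le$ |
|---|---|---|---|---|
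| 0 | $\ge2$ | 4.798 | 0.470 | 4.419 |
| 2 | $\ge3$ | 3.756, 3.797 | 0 | 3.744 |
| 3 | $\ge4$ | 3.233, 3.520 | 0 | 3.155 |
| 4 | $\ge4$ | 2.808, 2.880, 3.102 | 0 | 2.764 |
| 5 | $\ge4$ | 2.449, 2.373, 2.910 | 0.118 | 2.320 |

In each row, every value of $W$ exceeds the last entry. This contradicts (7).

The only remaining case is $w=4$, $n=3$, where the weights are $2,0,-2$. The left side of (7) is then at least $(2\cdot2.808+3.102)/3=2.906$. Since $R<0.261$, the right side is less than $2.895$. This case is also impossible.

### 3.4. In motivic weight 6

Here $\ell=\log3$.

**Step 1: $n\ge5$.** Then $R<0$. Let $\nu$ have mass $69/200$ at each of $\pm3$, mass $22/200$ at each of $\pm2$, and mass $9/200$ at each of $\pm1$. For $a=3,2,1,0$, the values of $U_\nu(a)$ are
$$1.07785,\qquad 0.99978,\qquad 0.89041,\qquad 0.82957,$$
and $K(\nu,\nu)=1.043805$. With $\theta=1/2$ we obtain $W(a)>1.425$ for every $a$. The right side of (7) is less than $1.411$, a contradiction.

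**Step 2: $n=4$.** The weights are $\pm3,\pm b$, and $2\ell+R<2.315$. For $b=0,1,2,3$, formula (8) gives
$$8K(\mu,\mu)=9.810,\quad 8.644,\quad 8.612,\quad 9.544 .$$
If $b=0$ or $3$, then $D<0$, which is impossible. If $b=1$ or $2$, then $D<0.162$ and $u(\mu)\ge(u_6+u_4)/2>0.789$. The left side of (5) then exceeds $0.057$, while the right side is less than $0.049$.

**Step 3: $n=3$.** The weights are $3,0,-3$. We have
$$K(\mu,\mu)=\frac{3\kappa_0+4\kappa_3+2\kappa_6}9>1.093,\qquad u(\mu)=\frac{2u_6+u_0}{3}\ge0.963 .$$
Since $2\ell+R<2.651$, we get $D<0.465$. The left side of (5) exceeds $0.170$, while the right side is less than $0.140$.

### 3.5. In motivic weights 7 and 9

Here $\ell=\log2$, the dimension $n$ is even, and $\mu$ is supported on $\{\pm\frac12,\dots,\pm\frac92\}$. Let $\nu$ be the symmetric probability measure on this set given by the following table.

| $a$ | 9/2 | 7/2 | 5/2 | 3/2 | 1/2 |
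|---|---|---|---|---|---|
| $338\,\nu(a)$ | 82 | 26 | 22 | 20 | 19 |
| $338000\,U_\nu(a)$ | 241919 | 241853 | 241737 | 241460 | 241100 |

By Lemma 2.5, $K(\mu,\mu)\ge2\min U_\nu-\max U_\nu>0.710$. Therefore
$$D<2\log2+R-1.420.\tag{9}$$

**Step 1: $n\ge8$.** Then $R<0$, and (9) gives $D<0$, which is impossible.

**Step 2: $n=6$.** Here $2\ell+R<1.4516$, so $D<0.0316$. Inequality (5) gives $3u(\mu)<1.333$.

Write $V=I_{v_1}\oplus I_{v_2}\oplus I_{v_3}$, so that $3u(\mu)=u_{v_1}+u_{v_2}+u_{v_3}$. Since $2u_9+u_5\ge1.337$, every $v_i$ is $7$ or $9$. Thus $\mu$ has mass $1/2$ on each of the pairs $\{\frac72,\frac92\}$ and $\{-\frac72,-\frac92\}$. It follows that
$$K(\mu,\mu)\ge\frac{\kappa_0+\kappa_1}4+\frac{\kappa_9}2=0.7865 .$$
This gives $D<1.4516-1.573<0$, a contradiction.

**Step 3: $n=4$.** The right side of (8) decreases when $a$ increases. For $a=\frac92$ and $b=\frac12,\frac32,\dots,\frac92$, its values are
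$$7.106,\quad 6.435,\quad 6.355,\quad 6.770,\quad 7.960 .$$
So $J_{F_*}(V\otimes V)\ge6.355>\frac83+5\log2$. By (4), this forces $N(\Pi\times\Pi^\vee)>2^{10}$. We now show that $N(\Pi)\le4$ implies $N(\Pi\times\Pi^\vee)\le2^{10}$.

If $N(\Pi)\le3$, this follows from Proposition 1.2(3), since $3^6<2^{10}$.

Suppose that $N(\Pi)=4$. Let $\sigma$ be the Langlands parameter of $\Pi_2$, a representation of $W_{\mathbb Q_2}\times\mathrm{SU}(2)$ of Artin exponent $2$. Write $[d]$ for the irreducible representation of $\mathrm{SU}(2)$ of dimension $d$. An irreducible summand $X\otimes[d]$ of $\sigma$ has exponent $d-1$ if $X$ is unramified. Otherwise it has exponent $d\,a(X)$, where $a(X)\ge\dim X$, with equality exactly when $X$ is tame.

No character of $\mathbb Q_2^\times$ has exponent $1$. Apart from unramified characters, the summands of $\sigma$ are therefore one of the following:

1. two unramified twists of $[2]$;
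2. one unramified twist of $[3]$;
3. one tame irreducible representation of $W_{\mathbb Q_2}$ of dimension $2$;
4. one character of exponent $2$.

In case 4, the central character of $\Pi$ would be the odd Dirichlet character of conductor $4$. This is impossible, because $\det V=\mathbf 1$ in odd motivic weight.

In the other three cases $\sigma\otimes\sigma^\vee$ is tame. Its exponent is then $16$ minus the number of irreducible $\mathrm{SU}(2)$-summands in its inertia invariants. This number is $8$, $6$ and $6$ respectively. The exponent is thus at most $10$, as required.

This completes the proof of Theorem A. ∎

## 4. Abelian varieties

*Proof of Theorem C.* Write $\Pi_A=\Pi_1\boxplus\dots\boxplus\Pi_r$ with each $\Pi_i$ cuspidal. The archimedean parameter of $\Pi_A$ is $I_1^{\oplus g}$. Hence that of $\Pi_i$ is $I_1^{\oplus g_i}$, with $\sum g_i=g$, and each $\Pi_i$ is algebraic of motivic weight $1$. Compatibility at the finite places gives
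$$N_A=\prod_iN(\Pi_i).$$

The newforms of weight $2$ and level at most $13$ are the form of level $11$ and the two conjugate forms of level $13$ attached to $J_1(13)$. Together with Theorem B, this shows that $N(\Pi_i)>13^{g_i}$ unless $\Pi_i$ comes from one of these three forms. Therefore
$$N_A\ge11^a13^{g-a}\ge11^g .$$

Suppose that the first inequality is an equality. Then every $\Pi_i$ comes from one of the three forms. The Frobenius traces of $A$ are rational, so the two forms of level $13$ occur equally often. Thus $A$ and $X_0(11)^a\times J_1(13)^{(g-a)/2}$ have the same Euler factors, and they are isogenous by Faltings' theorem [Fa]. Conversely, this product has conductor $11^a13^{g-a}$.

Finally, $N_A=11^g$ holds exactly when both inequalities are equalities, that is, when $A$ is isogenous to $X_0(11)^g$. ∎

*Remark.* Let $X$ be a smooth projective variety over $\mathbb Q$, and let $w\in\{1,3,5,7,9\}$. Suppose that $H^w(X)$ is automorphic in the same sense. Its cuspidal constituents have odd motivic weight at most $w$, and $M$ is nonincreasing on these weights. Theorem A then shows that the conductor of $H^w(X)$ is at least $M(w)^{b_w(X)/2}$.

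## Appendix. Table of the extremal representations

Here $\eta$ is Dedekind's function, $q=e^{2\pi iz}$, and $E_2$ is the Eisenstein series of weight $2$ with constant term $1$.

| $w$ | conductor | character or newform |
|---|---|---|
| 0 | 3 | $\left(\frac{-3}{\cdot}\right)$ |
| 1 | 11 | $\eta(z)^2\eta(11z)^2$ |
| 2 | 7 | $\eta(z)^3\eta(7z)^3$ |
| 3 | 5 | $\eta(z)^4\eta(5z)^4$ |
| 4 | 4 | $\eta(z)^4\eta(2z)^2\eta(4z)^4$ |
| 5 | 3 | $\eta(z)^6\eta(3z)^6$ |
| 6 | 3 | $\eta(z)^6\eta(3z)^6\sum_{x,y\in\mathbb Z}q^{x^2+xy+y^2}$ |
| 7 | 2 | $\eta(z)^8\eta(2z)^8$ |
| 9 | 2 | $\eta(z)^8\eta(2z)^8\,(2E_2(2z)-E_2(z))$ |
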